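\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ac}{\mathcal A}\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}\newcommand{\Hc}{\mathcal H}
\newcommand{\Jc}{\mathcal J}\newcommand{\Kc}{\mathcal K}
\newcommand{\Mc}{\mathcal M}\newcommand{\Oc}{\mathcal O}
\newcommand{\Pc}{\mathcal P}\newcommand{\Sc}{\mathcal S}
\newcommand{\Wc}{\mathcal W}
\newcommand{\bg}{\mathfrak b}\renewcommand{\gg}{\mathfrak g}
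\newcommand{\hg}{\mathfrak h}\newcommand{\lie}{\mathfrak l}
\newcommand{\mg}{\mathfrak m}\newcommand{\nn}{\mathfrak n}
\newcommand{\pg}{\mathfrak p}\newcommand{\sg}{\mathfrak s}
\newcommand{\tg}{\mathfrak t}
\newcommand{\de}{{\rm d}}\newcommand{\ee}{{\rm e}}\newcommand{\ie}{{\rm i}}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\res}{res}

\title[$C^*$-algebras of type I solvable Lie groups]{The Raeburn--Rosenberg conjecture and solvability of the $C^*$-algebras of type I solvable Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{exponential Lie group; solvable $C^*$-algebra; Dixmier--Douady class}
\subjclass[2020]{Primary 22E27; Secondary 22D25, 46L55, 46L80}

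\begin{document}
\parskip=4pt

\begin{abstract}
We prove the conjecture of Raeburn and Rosenberg that every continuous-trace subquotient of the $C^*$-algebra of an exponential Lie group is Morita equivalent to a commutative $C^*$-algebra, and we characterize these subquotients by their coadjoint orbits. We also prove that the $C^*$-algebra of a connected solvable Lie group $G$ has a finite composition series with subquotients of the form $\Cc_0(\Gamma,\Kc(\Hc))$ if and only if $G$ is of type~I. If $G$ is exponential, then $\dim[\gg,\gg]+1$ subquotients suffice, and this bound is sharp.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we answer two questions on the $C^*$-algebra of a connected solvable Lie group $G$:
\begin{enumerate}[1.]
\item When is $C^*(G)$ \emph{solvable} in the sense of \cite{Dy78}? This means that there are ideals $\{0\}=\Jc_0\subseteq\cdots\subseteq\Jc_n=C^*(G)$ with $\Jc_j/\Jc_{j-1}\simeq\Cc_0(\Gamma_j,\Kc(\Hc_j))$, for locally compact Hausdorff spaces $\Gamma_j$ and separable Hilbert spaces $\Hc_j$. The smallest possible $n$ is the \emph{length}.
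\item If $G$ is exponential, which subquotients of $C^*(G)$ are of the form $\Cc_0(\Gamma,\Kc(\Hc))$? Raeburn and Rosenberg conjectured that every continuous-trace subquotient is Morita equivalent to a commutative $C^*$-algebra \cite[Conj.~4.18]{RaRo88}.
\end{enumerate}
We show that $C^*(G)$ is solvable exactly when $G$ is of type~I (Theorem~\ref{mainB}). We prove the Raeburn--Rosenberg conjecture, together with a geometric criterion for a subquotient to have continuous trace (Theorem~\ref{mainA}). Combining the two arguments gives the sharp bound $\dim[\gg,\gg]+1$ for the length of $C^*(G)$ when $G$ is exponential (Corollary~\ref{length}).

The closest earlier work is that of I.~and D.~Belti\c t\u a \cite{BB25a}. For completely solvable $G$, they proved that the subquotients supported in a single ultrafine layer have the form $\Cc_0(\Gamma,\Kc(\Hc))$, and deduced that $C^*(G)$ is solvable. The nilpotent case is in \cite{BBL17}. Currey \cite{Cu92} found a finite composition series with continuous-trace subquotients for exponential groups, and Pedersen \cite{Pe85} studied composition series for general solvable groups. The conjecture was known for two-step nilpotent groups \cite{LiRo96}, for some further families of nilpotent groups \cite{BBL17,BB25b}, and for the ideal of flat orbits of a nilpotent group \cite{GK22}.

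Our proof of the conjecture requires no continuous choice of polarizations. It uses the deformation of $G$ to the abelian group $\gg$. The link between this deformation and the Connes--Thom isomorphism is known \cite{Ni03}, and Goffeng and Kuzmin \cite{GK22} used deformations to trivialize the Dixmier--Douady class of the flat orbits. The new point is that the deformation can be localized to an arbitrary locally closed set of coadjoint orbits. The idea of reading multiplicities in $\widehat G$ from the way orbits accumulate is due, for nilpotent groups, to \cite{Lu90,AKLSS01}. For type~I groups we use the algebraic hull, as in \cite{Pu71}, and the Mackey analysis of abelian group actions, in the spirit of \cite{Ec96}. Semialgebraic geometry then provides the finiteness.

The paper is organized as follows. Section~\ref{prel} collects preliminaries. Section~\ref{fields} compares a subquotient with Hausdorff spectrum to the corresponding set of coadjoint orbits. Section~\ref{generic} constructs continuous-trace subquotients for type~I groups. The main results are stated and proved in Section~\ref{main}.

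\subsection*{General notation}
Lie algebras are denoted by Gothic letters. The stabilizer of $\xi$ in $G$ is $G(\xi)$, with Lie algebra $\gg(\xi)$. For $\xi\in\gg^*$ we put $\omega_\xi(x,y):=\xi([x,y])$. The $C^*$-algebras under study are separable, ideals are closed and two-sided, and $\Kc:=\Kc(\ell^2)$. Given a continuous map $\widehat\Ac\to Y$ and a locally closed set $Y_0\subseteq Y$, we write $\Ac[Y_0]$ for the subquotient whose spectrum is the preimage of $Y_0$, and $\Ac(y):=\Ac[\{y\}]$. If $Y$ is an orbit space, we also label subquotients by the corresponding unions of orbits. Our general references are \cite{Di64,RW98,Wi07}.

\section{Preliminaries}\label{prel}

\subsection{Continuous-trace algebras and $KK$-theory}
A $C^*$-algebra $\Sc$ has continuous trace if and only if its spectrum $\Gamma$ is Hausdorff and Fell's condition holds at every point. That is, near every point some element of $\Sc$ is represented by rank-one projections. We then denote the Dixmier--Douady class by $\delta(\Sc)\in H^3(\Gamma,\ZZ)$.

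\begin{lemma}\label{triv}
Let $\Sc$ have continuous trace and spectrum $\Gamma$ of finite covering dimension. Assume that all its irreducible representations are infinite-dimensional. Then $\Sc$ is solvable. If $\delta(\Sc)=0$, then $\Sc\simeq\Cc_0(\Gamma,\Kc)$.
\end{lemma}

\begin{proof}
The second assertion is \cite[10.9.3 and 10.8.7]{Di64}. Let $n=\dim\Gamma$. By \cite{Os71}, every open cover of $\Gamma$ has an open refinement that is a union of $n+1$ families of pairwise disjoint sets. Since $\delta(\Sc)$ vanishes locally, $\Gamma$ is covered by open sets $U_0,\dots,U_n$ on which it vanishes. Now apply the second assertion over each $U_j\setminus(U_0\cup\dots\cup U_{j-1})$.
\end{proof}

We write $KK_\Gamma$ for Kasparov's theory of $\Cc_0(\Gamma)$-algebras. The next lemma is a form of a standard fact in twisted $K$-theory.

\begin{lemma}\label{rankone}
Let $\Sc$ have continuous trace and spectrum $\Gamma$. If some $y\in KK_\Gamma(\Cc_0(\Gamma),\Sc)$ restricts to $\pm1\in K_0(\Sc(\gamma))=\ZZ$ for every $\gamma\in\Gamma$, then $\delta(\Sc)=0$.
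\end{lemma}

\begin{proof}
Represent $y$ by an operator $F\colon\Ec^+\to\Ec^-$ between Hilbert $\Sc$-modules that is unitary modulo operators which are compact locally on $\Gamma$. We may take $\Ec^\pm=\ell^2\otimes\Sc$. Choose an open cover $(U_i)$ of $\Gamma$, continuous fields of Hilbert spaces $\Hc_i$ whose algebras of compact operators are $\Sc[U_i]$, and $\Sc$-linear unitaries $g_{ij}\colon\Hc_j\to\Hc_i$ over $U_i\cap U_j$. Then $g_{ij}g_{jk}=\lambda_{ijk}g_{ik}$, and the scalar cocycle $\lambda$ represents $\delta(\Sc)$.

The operators $F\otimes1\colon\Ec^+\otimes_\Sc\Hc_i\to\Ec^-\otimes_\Sc\Hc_i$ form a Fredholm family over $U_i$, of locally constant index $n=\pm1$. The maps $1\otimes g_{ij}$ induce isomorphisms $h_{ij}$ between the determinant line bundles of these families. A scalar acts on a determinant line by its $n$-th power, so $h_{ij}h_{jk}=\lambda_{ijk}^nh_{ik}$. After refining the cover, the line bundles are trivial, and then $\lambda^{n}$ is a coboundary.
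\end{proof}

A $\Cc_0(\Gamma)$-algebra $\Ac$ is \emph{continuous} if the map from its primitive ideal space to $\Gamma$ is open. We need the following result of Dadarlat \cite[Th.~1.1]{Da09}, applied to the one-point compactification of $\Gamma$ with zero fibre at infinity.

\begin{theorem}\label{dad}
Let $\Gamma$ be a second countable, locally compact Hausdorff space of finite dimension, and let $\Ac,\Bc$ be separable nuclear continuous $\Cc_0(\Gamma)$-algebras. An element of $KK_\Gamma(\Ac,\Bc)$ is invertible if all its fibres are $KK$-equivalences.
\end{theorem}

We also use the characterization of induced algebras \cite{Ec90}, together with Green's imprimitivity theorem.
\begin{enumerate}
\item[(I)] Let a vector group $\EE$ act on $\Bc$, let $E$ be a closed subgroup, and let $\widehat\Bc\to\EE/E$ be continuous and equivariant. Then $\Bc\simeq\Ind_E^\EE\Bc(0)$, and $\Bc\rtimes\EE$ is Morita equivalent to $\Bc(0)\rtimes E$. If $E=\{0\}$, then $\Bc\simeq\Cc_0(\EE)\otimes\Bc(0)$.
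\end{enumerate}

\subsection{The orbit method}
Let $G$ be an exponential Lie group. The following facts can be found in \cite[Chs.~I and VI]{BC72} and \cite{LL94}.

The $G$-orbits in $\gg^*$, and in the dual of any ideal of $\gg$, are locally closed and diffeomorphic to Euclidean spaces. Every $\xi\in\gg^*$ has a polarization $\pg$ with $\xi+\pg^\perp\subseteq G\xi$. The representation $\pi_\xi:=\Ind_P^G\chi_\xi$, where $\chi_\xi(\exp x)=\ee^{\ie\xi(x)}$, is irreducible. It is a character if $G\xi=\{\xi\}$, and is infinite-dimensional otherwise. By the theorem of Leptin and Ludwig, $G\xi\mapsto[\pi_\xi]$ is a homeomorphism $\gg^*/G\to\widehat G$. We identify these two spaces and denote the open quotient map by $q\colon\gg^*\to\gg^*/G$.

Let $\lie=\ker\lambda$ be an ideal of codimension one, where $\lambda\in\gg^*$. Let $\res\colon\gg^*\to\lie^*$ be the restriction map and put $\nu=\res\xi$. Then one of the following holds:
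\begin{enumerate}[(a)]
\item $G\xi=\res^{-1}(G\nu)$, $G(\nu)\subseteq L$, and $\pi_\xi\simeq\Ind_L^G\pi_\nu$;
\item $G(\nu)=G(\xi)$, $G\nu=L\nu$, and $\pi_\xi|_L\simeq\pi_\nu$.
\end{enumerate}

Fix a scalar product on $\gg$ and an orthonormal basis $x_1,\dots,x_m$.

\begin{lemma}\label{ineq}
For all $\eta,\zeta\in\gg^*$ and every smooth vector $v$ of $\pi_\eta$,
\[
\sum_{j=1}^m\|(\de\pi_\eta(x_j)-\ie\zeta(x_j))v\|^2\ge\dist(\zeta,G\eta)^2\,\|v\|^2 .
\]
\end{lemma}

\begin{proof}
The vector $v$ is a smooth function on $G$ with $v(gp)=\chi_\eta(p)^{-1}\Delta(p)v(g)$ for $p\in P$, where $\Delta$ is a positive character. If $x\in\Ad(g)\pg$, then $(\de\pi_\eta(x)v)(g)=(\ie(g\eta)(x)+a)v(g)$ with $a\in\RR$. For such $x$ of norm one, the Cauchy--Schwarz inequality gives
\[
\sum_j|((\de\pi_\eta(x_j)-\ie\zeta(x_j))v)(g)|^2\ge|(g\eta-\zeta)(x)|^2|v(g)|^2 .
\]
The supremum of $|(g\eta-\zeta)(x)|$ over these $x$ is $\dist(\zeta,g(\eta+\pg^\perp))$, which is at least $\dist(\zeta,G\eta)$. Now integrate over $G/P$.
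\end{proof}

\subsection{Bicharacters of abelian groups}
Let $\Pc$ be a finite-dimensional real vector space, $E$ a closed subgroup that spans $\Pc$, and $\Wc$ the identity component of $E$. Thus $E/\Wc$ is a lattice in $\Pc/\Wc$.

An action of $E$ on $\Kc(\Hc)$ is implemented by unitaries $U_x$. Its Mackey obstruction is determined by the continuous alternating bicharacter $c(x,y):=U_xU_yU_x^{-1}U_y^{-1}$. We say that $c$ is \emph{of type~I} if $\Kc(\Hc)\rtimes E$ is of type~I. In that case the homomorphism $h\colon E\to\widehat E$, $x\mapsto c(x,\cdot)$, has closed range \cite[\S3]{BK73}. In any case, the primitive ideal space of $\Kc(\Hc)\rtimes E$ is homeomorphic to the dual of $E^c:=\ker h$, and the dual action on it is transitive \cite[Prop.~34]{Gr78}.

\begin{lemma}\label{constant}
Let $E$ act on a continuous-trace algebra $\Bc$, trivially on $\widehat\Bc$, with the same type~I bicharacter $c$ at every point. Then $\Bc\rtimes E$ has continuous trace, and its spectrum is locally homeomorphic to $\widehat\Bc\times\widehat{E^c}$.
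\end{lemma}

\begin{proof}
Let $\alpha$ be the given action. Let $\theta$ be an action on $\Kc$ with bicharacter $c$, and let $\bar\theta$ be its conjugate. The type~I algebra $\Kc\rtimes_\theta E$ satisfies Fell's condition somewhere, hence everywhere by transitivity. So it has continuous trace.

The action $\alpha\otimes\bar\theta$ is pointwise unitary. Since $E$ is abelian and compactly generated, it is locally unitary by Rosenberg's theorem \cite{Ro86}. Moreover $\bar\theta\otimes\theta$ is unitary. Hence $\alpha$ is Morita equivalent to $\alpha\otimes\bar\theta\otimes\theta$, which locally on $\widehat\Bc$ is exterior equivalent to ${\rm id}\otimes{\rm id}\otimes\theta$. So, locally on $\widehat\Bc$, the algebra $\Bc\rtimes E$ is Morita equivalent to $\Bc\otimes(\Kc\rtimes_\theta E)$.
\end{proof}

Let $\beta$ be an alternating bilinear form on $\Pc$. Let $\Wc^\beta$ be the $\beta$-orthogonal of $\Wc$, and let $\Mc$ be the image of $\Wc^\beta$ in $\Pc/\Wc$. Then $\beta$ induces a form $\beta_\Mc$ on $\Mc$, and we set
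\[
\inv\beta:=(\rank\beta|_\Wc,\ \Mc,\ \beta_\Mc).
\]
Let $\GL(\Pc,\Wc)$ be the group of linear automorphisms of $\Pc$ that preserve $\Wc$ and induce the identity on $\Pc/\Wc$. Its elements preserve $E$.

\begin{lemma}\label{normal}
\begin{enumerate}[{\rm(i)}]
\item Forms with the same value of $\inv$ lie in the same $\GL(\Pc,\Wc)$-orbit.
\item Let $\varepsilon$ be an alternating bicharacter of $E/\Wc$ whose values are roots of unity. If $c=\varepsilon\,\ee^{\ie\beta}$ is of type~I, then $\inv\beta$ belongs to a countable set that depends only on $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Wc_0=\Wc\cap\Wc^\beta$.

(i) Write $\Wc=\Wc_0\oplus\Wc_1$, so that $\beta$ is nondegenerate on $\Wc_1$. Fix a basis of $\Pc/\Wc$ whose first $k$ vectors span $\Mc$, and lift it to vectors $p_1,\dots,p_s$ orthogonal to $\Wc_1$. Then $p_1,\dots,p_k\in\Wc^\beta$, while the functionals $\beta(\cdot,p_j)$, $j>k$, are linearly independent on $\Wc_0$. So $\Wc_0$ has a basis consisting of vectors $w_{k+1},\dots,w_s$ with $\beta(w_i,p_j)=\delta_{ij}$ and of vectors in the radical of $\beta$. By adding combinations of the $w_i$ to the $p_j$, we can arrange that $\beta(p_i,p_j)=0$ whenever $j>k$. Adjoining a symplectic basis of $\Wc_1$ gives a basis of $\Pc$ in which the matrix of $\beta$ depends only on $\inv\beta$.

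(ii) The intersection of the closed group $h(E)$ with the torus $\widehat{E/\Wc}$ is $h(E\cap\Wc^\beta)$, which is therefore compact. Since $\Wc_0$ is open in $E\cap\Wc^\beta$, the open mapping theorem shows that $h(\Wc_0)$ is closed and of finite index in $h(E\cap\Wc^\beta)$. By the proof of (i), $h(\Wc_0)$ is the image in the torus of the annihilator of $\Mc$. Hence $\Mc$ is spanned by lattice vectors. The characters in $h(\Wc_0)$ are trivial on $E\cap\Wc^\beta$, so $c$ has finite order on $E\cap\Wc^\beta$. Thus $\beta_\Mc$ takes values in $2\pi\mathbb Q$ on lattice vectors. This leaves only countably many possibilities for $\inv\beta$.
\end{proof}

\section{Continuous fields defined by coadjoint orbits}\label{fields}

Throughout this section $G$ is an exponential Lie group.

\subsection{The deformation to the abelian group $\gg$}
For $t\in[0,1]$ let $G_t$ be the space $\gg$ with the product
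\[
x*_ty=t^{-1}\log(\exp(tx)\exp(ty))\quad(t>0),\qquad x*_0y=x+y,
\]
which is smooth in $(t,x,y)$. Let $\Dc=\Dc_G$ be the $C^*$-algebra of this bundle of groups. It is a type~I $\Cc([0,1])$-algebra with $\Dc(0)=\Cc_0(\gg^*)$ and $\Dc[(0,1]]\simeq\Cc_0((0,1],C^*(G))$. Its irreducible representations are the integrated forms of
\[
\rho_{t,\xi}(x)=\pi_{\xi/t}(\exp(tx))\quad(t>0),\qquad\rho_{0,\xi}(x)=\ee^{\ie\xi(x)}.
\]

\begin{lemma}\label{cont}
The map $p\colon\widehat\Dc\to\gg^*/G$, $[\rho_{t,\xi}]\mapsto G\xi$, is continuous.
\end{lemma}

\begin{proof}
On the open set where $t>0$ this follows from the Leptin--Ludwig theorem. On the fibre over $0$ we have $p=q$. It therefore suffices to show that if $\rho_n:=\rho_{t_n,\xi_n}\to\rho_{0,\xi}$ with $t_n>0$, then $\dist(\xi,G\xi_n)\to0$ along a subsequence.

After passing to a subsequence, there are unit vectors $w_n$ whose vector states converge to $\rho_{0,\xi}$ \cite[3.4.11]{Di64}. Since the limit is multiplicative,
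\begin{equation}\label{eig}
\|\rho_n(a)w_n-\rho_{0,\xi}(a)w_n\|\to0\qquad(a\in\Dc).
\end{equation}
Choose $f\in\Cc_c^\infty([0,1]\times\gg)$ with $\rho_{0,\xi}(f)=1$, and put
\[
f_j(t,y):=\tfrac{\de}{\de s}\big|_{s=0}f(t,(-sx_j)*_ty).
\]
Then $f_j\in\Cc_c^\infty([0,1]\times\gg)$ and $\rho_{0,\xi}(f_j)=\ie\xi(x_j)$. The vectors $v_n:=\rho_n(f)w_n$ are smooth, and $t_n\de\pi_{\xi_n/t_n}(x_j)v_n=\rho_n(f_j)w_n$. Lemma~\ref{ineq}, with $\eta=\xi_n/t_n$ and $\zeta=\xi/t_n$, gives
\[
\dist(\xi,G\xi_n)^2\|v_n\|^2\le\sum_j\|\rho_n(f_j)w_n-\ie\xi(x_j)v_n\|^2 .
\]
By \eqref{eig}, the right-hand side tends to $0$ and $\|v_n\|\to1$.
\end{proof}

Thus every locally closed invariant set $X\subseteq\gg^*$ defines a $\Cc([0,1])$-algebra $\Dc[X]$, with evaluation maps
\[
\Cc_0(X)\xleftarrow{\ \ev_0\ }\Dc[X]\xrightarrow{\ \ev_1\ }C^*(G)[X].
\]
Call a $\Cc([0,1])$-algebra \emph{$K$-constant} if all its evaluation maps induce isomorphisms in $K$-theory. The algebra $\Bc$ is $K$-constant if and only if $\Cc_0(\RR)\otimes\Bc$ is. By naturality of the Connes--Thom isomorphism \cite{Co81}, the same is true of $\Bc\rtimes\RR$, for any $\Cc([0,1])$-linear action.

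\begin{proposition}\label{orbit}
For every $\xi\in\gg^*$, the algebra $\Dc_G[G\xi]$ is $K$-constant.
\end{proposition}

\begin{proof}
We use induction on $\dim\gg$, the case $\gg=\{0\}$ being trivial. Take $\lie=\ker\lambda$ and $\nu=\res\xi$ as in Section~\ref{prel}, and choose $x_0$ with $\lambda(x_0)=1$. The decompositions $G_t=L_t\rtimes\RR x_0$ give $\Dc_G=\Dc_L\rtimes\RR$, where $s\in\RR$ acts on $L_t$ by $\ee^{ts\ad x_0}$.

For $\eta\in\gg^*$, the restriction of $\rho_{t,\eta}$ to $\Dc_L$ is either $\rho_{t,\res\eta}$ or the direct integral of the representations $\rho_{t,\exp(sx_0)\res\eta}$ over $s\in\RR$. Hence, for a $G$-invariant open set $Y\subseteq\lie^*$, it vanishes on $\Dc_L[Y]$ if and only if $\res\eta\notin Y$. It follows that
\begin{equation}\label{restr}
\Dc_L[Y]\rtimes\RR=\Dc_G[\res^{-1}(Y)]
\end{equation}
for such $Y$, and then for all locally closed $G$-invariant $Y$.

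In case (a), let $s\in\RR$ act on every $L_t$ by $\ee^{s\ad x_0}$. The map from the spectrum of $\Dc_L[G\nu]$ to $G\nu/L\simeq G/L=\RR$ is continuous and equivariant for this action. By (I) we obtain a $\Cc([0,1])$-linear isomorphism $\Dc_L[G\nu]\simeq\Cc_0(\RR)\otimes\Dc_L[L\nu]$. So $\Dc_L[G\nu]$ is $K$-constant by induction. By \eqref{restr}, so is $\Dc_G[G\xi]$.

In case (b), $\Dc_G[\res^{-1}(L\nu)]$ is $K$-constant by induction and \eqref{restr}. Since $\res\colon G\xi\to L\nu$ is a homeomorphism, so is the map $G\xi\times\RR\to\res^{-1}(L\nu)$, $(\eta,s)\mapsto\eta+s\lambda$. Multiplication by $\ee^{\ie s\lambda}$ defines an action of $\RR$ on $\Dc_G$ that transforms $\rho_{t,\eta}$ into $\rho_{t,\eta+s\lambda}$. So (I) gives a $\Cc([0,1])$-linear isomorphism $\Dc_G[\res^{-1}(L\nu)]\simeq\Cc_0(\RR)\otimes\Dc_G[G\xi]$, and the assertion follows.
\end{proof}

\subsection{Subquotients with Hausdorff spectrum}

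\begin{hypothesis}\label{hyp}
In this subsection $X\subseteq\gg^*$ is locally closed and invariant, $\Gamma:=X/G$ is Hausdorff, and $\Sc:=C^*(G)[X]$.
\end{hypothesis}

Then $\Gamma$ is locally compact and second countable. We write $\Oc_\gamma$ for the orbit $\gamma\in\Gamma$ viewed as a subset of $\gg^*$, and $X_V:=q^{-1}(V)$ for $V\subseteq\Gamma$.

Fix $\xi\in X$ and a linear complement $\mg$ of $\gg(\xi)$ in $\gg$. Put $\gamma_0=q(\xi)$ and $\Phi(y,\eta):=\exp(y)\eta$. The restriction of $\Phi$ to $\mg\times(\xi+\mg^\perp)$ has invertible differential at $(0,\xi)$, and both $X$ and $G\xi$ are locally closed. So there are arbitrarily small open balls $B\subseteq\mg$ and $\Omega\subseteq\xi+\mg^\perp$, centred at $0$ and $\xi$, with the following properties:
\begin{itemize}
\item $\Phi$ maps $B\times\Omega$ diffeomorphically onto an open subset of $\gg^*$;
\item $\omega_\eta|_\mg$ is nondegenerate for all $\eta\in\Omega$;
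\item $X\cap\overline\Omega$ is compact and $G\xi\cap\overline\Omega=\{\xi\}$.
\end{itemize}
The first property shows that $q\colon X\cap\Omega\to\Gamma$ is open. We define
\[
k(\gamma):=\operatorname{card}(\Oc_\gamma\cap\Omega),\qquad\text{so that }k(\gamma_0)=1.
\]

\begin{lemma}\label{slice}
There is a compact neighbourhood $V$ of $\gamma_0$ such that $X_V\cap\Omega$ is compact and, for all $\gamma\in V$, we have $1\le k(\gamma)<\infty$ and $\dim\Oc_\gamma=\dim\mg$. Moreover, $\dim\Gamma\le\dim\gg$.
\end{lemma}

\begin{proof}
The compact set $q(X\cap\partial\Omega)$ does not contain $\gamma_0$. Choose $V\subseteq q(X\cap\Omega)$ disjoint from it. Then $X_V\cap\Omega$ is compact, and $\Oc_\gamma\cap\Omega$ is compact and nonempty for $\gamma\in V$.

At a point $\eta\in\Oc_\gamma\cap\Omega$, the subspace $\mg\eta\subseteq T_\eta\Oc_\gamma$ is symplectic and complementary to $\mg^\perp$ in $\gg^*$. So the intersection is transverse. Its tangent space $T_\eta\Oc_\gamma\cap\mg^\perp$ is the symplectic orthogonal of $\mg\eta$. Thus $\Oc_\gamma\cap\Omega$ is a compact symplectic submanifold of $\Oc_\gamma$, without boundary, of dimension $\dim\Oc_\gamma-\dim\mg$. The symplectic form of the contractible manifold $\Oc_\gamma$ is exact, so this dimension is $0$ by Stokes' theorem.

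Finally, an open map with finite fibres between separable metrizable spaces does not raise dimension \cite[\S1.12]{En78}. So the interior of $V$ has dimension at most $\dim\gg$. Since $\xi$ is arbitrary, $\dim\Gamma\le\dim\gg$.
\end{proof}

\begin{proposition}\label{KK}
The maps $\ev_0\colon\Dc[X]\to\Cc_0(X)$ and $\ev_1\colon\Dc[X]\to\Sc$ are $KK_\Gamma$-equivalences.
\end{proposition}

\begin{proof}
The three algebras are $\Cc_0(\Gamma)$-algebras of type~I, and the two maps are $\Cc_0(\Gamma)$-linear. For every $t$, the map $p$ from the spectrum of $\Dc[X](t)$ to $\Gamma$ is open: it is $q$ for $t=0$ and a homeomorphism for $t>0$. Hence $p$ is open on the spectrum of $\Dc[X]$, and all three algebras are continuous.

By Proposition~\ref{orbit}, the fibres of $\ev_0$ and $\ev_1$ over each $\gamma\in\Gamma$ induce isomorphisms in $K$-theory. Separable type~I algebras satisfy the universal coefficient theorem \cite{RS87}, so these fibres are $KK$-equivalences. Theorem~\ref{dad} now applies, by Lemma~\ref{slice}.
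\end{proof}

Put $\mu:=[\ev_0]^{-1}\otimes[\ev_1]\in KK_\Gamma(\Cc_0(X),\Sc)$. Its fibre over $\gamma$ maps a generator of $K^0(\Oc_\gamma)\simeq\ZZ$ to $\pm1\in K_0(\Sc(\gamma))$.

\begin{proposition}\label{fell}
The algebra $\Sc$ satisfies Fell's condition at $\gamma_0$ if and only if $k=1$ near $\gamma_0$.
\end{proposition}

\begin{proof}
Take $V$ as in Lemma~\ref{slice}. Then $\Phi$ embeds $B\times(X_V\cap\Omega)$ as an open subset of $X_V$, and the second factor is compact. Let $u\in K^0(X_V)$ be the image of $b\otimes1$, where $b$ generates $K^0(B)$.

For $\gamma\in V$, the restriction of $u$ to $\Oc_\gamma$ is the sum of the images of $b$ under the $k(\gamma)$ open embeddings $\Phi(\cdot,\eta)\colon B\to\Oc_\gamma$, where $\eta\in\Oc_\gamma\cap\Omega$. Such an embedding pulls the symplectic orientation back to the orientation of $\mg$ defined by $\omega_\eta|_\mg$. This orientation does not depend on $\eta$, since $\Omega$ is connected. So $u|_{\Oc_\gamma}$ is $k(\gamma)$ times a generator. Consequently $\mu(u)\in K_0(\Sc[V])$ restricts to $\pm k(\gamma)$ at $\gamma$.

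After shrinking $V$, there is a projection $e\in\Sc[V]$ with $\rank e(\gamma_0)=1$. For any such $e$, the class $[e]$ agrees with one of the classes $\pm\mu(u)$ at $\gamma_0$. By continuity of $K$-theory, the two classes agree over a neighbourhood of $\gamma_0$. Hence $\rank e(\gamma)=k(\gamma)$ near $\gamma_0$, which proves both implications.
\end{proof}

\begin{theorem}\label{DD}
If $\Sc$ has continuous trace, then $\delta(\Sc)=0$.
\end{theorem}

\begin{proof}
By Proposition~\ref{fell}, the open map $q\colon X_U\cap\Omega\to U$ is a homeomorphism for every sufficiently small open neighbourhood $U$ of $\gamma_0$. Thus $\Phi$ gives a basis of neighbourhoods of $\xi$ in $X$ of the form $B\times U$, on which $q$ is the projection onto $U$. The $B$-coordinate is the restriction of a smooth map defined near $\xi$ in $\gg^*$.

Since $\xi$ is arbitrary, the orbits in $X$ are equi-locally contractible. They are also contractible and closed in the completely metrizable space $X$. The map $q$ is open, and $\Gamma$ is metrizable and finite-dimensional. Under these conditions Michael's selection theorem \cite[Th.~1.2]{Mi56} provides a continuous section $s\colon\Gamma\to X$ of $q$.

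The orbit dimension is locally constant by Lemma~\ref{slice}. Hence the orthogonal complements of the spaces $\gg(s(\gamma))$ in $\gg$ form a vector bundle $\mathcal V$ over $\Gamma$. It is symplectic with respect to the forms $\omega_{s(\gamma)}$, so it admits a complex structure. Define
\[
\Psi\colon\mathcal V\to X,\qquad\Psi(\gamma,y):=\exp(y)s(\gamma).
\]
In the above charts, the $B$-coordinate of $\Psi(\gamma,y)$ is smooth in $y$, and its derivative is jointly continuous and invertible at $y=0$. By the inverse function theorem with parameters, $\Psi$ is an open embedding near each point of the zero section. As $\Psi$ preserves fibres, a partition of unity yields a continuous function $\epsilon>0$ on $\Gamma$ such that $\Psi$ is an open embedding on $\{(\gamma,y):\|y\|<\epsilon(\gamma)\}\simeq\mathcal V$.

The Thom class of $\mathcal V$ therefore pushes forward to an element $\tau\in KK_\Gamma(\Cc_0(\Gamma),\Cc_0(X))$. Its fibre over $\gamma$ generates $K^0(\Oc_\gamma)$, because $\Oc_\gamma$ is a Euclidean space. Now Lemma~\ref{rankone} applies to $\tau\otimes\mu$.
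\end{proof}

\section{Continuous-trace subquotients for groups of type I}\label{generic}

In this section $G=\widetilde G/Z$ is a connected solvable Lie group of type~I, where $\widetilde G$ is simply connected and $Z$ is discrete and central.

\subsection{Reduction to an action of a vector group}
Let $N$ be the identity component of the closure of $Z[\widetilde G,\widetilde G]$. It is a simply connected nilpotent normal subgroup, of dimension $d:=\dim\overline{[G,G]}$. The image of $Z$ in the vector group $V:=\widetilde G/N$ is discrete.

Put $Z_0:=Z\cap N$ and $G':=\widetilde G/Z_0$. Every character of $Z/Z_0$ extends to $V$. So every factor representation of $G'$ becomes a representation of $G$ after multiplication by a character. Thus $G'$ is of type~I. Moreover, $C^*(G)$ is a quotient of $C^*(G')$.

By Ado's theorem we may regard $\gg$ as a Lie algebra of real matrices in which $\nn$ consists of nilpotent matrices. Let $\overline G$ be the identity component of the real Zariski closure of the corresponding matrix group, and let $H$ be its universal covering group. We use the following standard facts on algebraic groups (see \cite{Bo91}).

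We have $[\hg,\hg]=[\gg,\gg]$. Hence $\widetilde G$ and $N$ are closed normal subgroups of $H$, and $A:=H/N$ is a vector group containing $V$. The group $Z_0$ is central in $H$. The group $\overline G/N$ is the product of a compact torus $T$, a connected split torus and a unipotent group. Accordingly $A=\tg\oplus\bg$, where $\bg$ corresponds to the last two factors and $T=\tg/\Lambda$. The lattice $\Lambda$ is the image of the kernel of $H\to\overline G$, which is central in $H$. The preimage $\sg\subseteq\hg$ of $\bg$ acts on $\nn$ with real eigenvalues.

Let $Q\subseteq A^*$ be the annihilator of $V$, and put
\[
\Ac:=\Cc_0(A)\rtimes(H/Z_0),\qquad\EE:=A\oplus Q .
\]
We define an action $\alpha$ of $\EE$ on $\Ac$ as follows. An element $a\in A$ fixes $H$ and maps $f\in\Cc_0(A)$ to $f(\cdot+a)$. An element $\chi\in Q$ fixes $\Cc_0(A)$ and multiplies $h\in H$ by $\ee^{\ie\chi(hN)}$.

By the imprimitivity theorem, $\Ac$ is Morita equivalent to $C^*(N/Z_0)$. So $\widehat\Ac$ is the set of $N$-orbits of those $\nu\in\nn^*$ for which $\pi_\nu$ is trivial on $Z_0$; we call such $\nu$ \emph{integral}. On $\widehat\Ac$, the group $A$ acts through the action of $H$ on $\nn^*$, and $Q$ acts trivially.

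For an $H$-invariant open set $X\subseteq\nn^*$, let $C^*(G)_X$ be the ideal of $C^*(G)$ generated by the image of $C^*(N)[X]$. For locally closed $H$-invariant $X$, define $C^*(G)_X$ as the corresponding subquotient. The same notation applies to $G'$.

\begin{lemma}\label{morita}
The algebra $\Ac[X]\rtimes\EE$ is Morita equivalent to $C^*(G')_X$. In particular it is of type~I.
\end{lemma}

\begin{proof}
We have $\Ac\rtimes A=\Kc(L^2(A))\rtimes(H/Z_0)\simeq\Kc(L^2(A))\otimes C^*(H/Z_0)$. Here $Q$ acts only on the second factor, by the dual action. Hence
\[
\Ac\rtimes\EE\simeq\Kc(L^2(A))\otimes\bigl(\Cc_0(A/V)\rtimes(H/Z_0)\bigr),
\]
which is Morita equivalent to $C^*(G')$ by the imprimitivity theorem. The isomorphisms respect the canonical maps from $C^*(N)$ into the multiplier algebras. For $H$-invariant open $X$, a representation of $G'$ annihilates $C^*(N)[X]$ if and only if the representation of $H/Z_0$ induced from it does. So the ideals associated with $X$ correspond, and the assertion follows.
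\end{proof}

\subsection{Stabilizers and Mackey obstructions}
Let $\nu\in\nn^*$. The stabilizer $\overline G(\nu)N/N$ of $N\nu$ in $\overline G/N$ has finitely many components. Its Lie algebra is algebraic, hence stable under the real Jordan decomposition. So this stabilizer is the product of a closed subgroup $T_\nu\subseteq T$ and a subspace $\bg_\nu\subseteq\bg$.

Let $\widetilde T_\nu\subseteq\tg$ be the preimage of $T_\nu$. The stabilizer of $N\nu$ in $\EE$ and its linear span are
\[
E_\nu=\widetilde T_\nu\oplus\bg_\nu\oplus Q,\qquad\Pc_\nu=\tg\oplus\bg_\nu\oplus Q .
\]
Every $x\in\bg_\nu$ has a lift $\tilde x\in\sg(\nu)$. The formula
\[
\beta_\nu\bigl((t,x,\chi),(t',x',\chi')\bigr):=-\nu([\tilde x,\tilde x'])+\chi'(t+x)-\chi(t'+x')
\]
defines an alternating form on $\Pc_\nu$ that does not depend on the lifts. The following computation is in essence that of \cite{AK71}.

\begin{lemma}\label{mackey}
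If $\nu$ is integral, then the bicharacter of the action of $E_\nu$ on $\Ac(N\nu)$ is $c_\nu=\varepsilon_\nu\,\ee^{\ie\beta_\nu}$, where $\varepsilon_\nu$ is lifted from the finite group of components of $T_\nu$.
\end{lemma}

\begin{proof}
The representation of $\Ac$ associated with $\nu$ acts on functions $F$ on $H$ that satisfy $F(hn)=\pi_\nu(n)^{-1}F(h)$. For $g\in H(\nu)$, choose a unitary $R_g$ with $R_g\pi_\nu(n)R_g^{-1}=\pi_\nu(gng^{-1})$. Then $\alpha_{gN}$ is implemented by $(U_gF)(h)=R_gF(hg)$. For $\chi\in Q$, the automorphism $\alpha_\chi$ is implemented by multiplication by $\ee^{\ie\chi}$. This gives the stated values of $c_\nu$ on all pairs involving $Q$.

If $g$ is central in $H$, we may take $R_g=1$, and then $U_g$ commutes with every $U_{g'}$. So the restriction of $c_\nu$ to $\widetilde T_\nu\oplus\bg_\nu$ descends to $T_\nu\times\bg_\nu$. As $T_\nu$ is compact, it pairs trivially with $\bg_\nu$ and with its own identity component. We let $\varepsilon_\nu$ be the resulting pairing on the component group of $T_\nu$.

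It remains to compute $c_\nu$ on $\bg_\nu$. The space $\nn$ has a complete flag $(\nn_j)$ of $\sg$-invariant subspaces. The Vergne polarization $\pg=\sum_j\nn_j(\nu|_{\nn_j})$ is invariant under the connected group $S_\nu$ with Lie algebra $\sg(\nu)$. Realize $\pi_\nu$ as $\Ind_P^N\chi_\nu$. For $g\in S_\nu$ we can take $(R_gf)(n)=j(g)f(g^{-1}ng)$, where the positive character $j$ makes $R_g$ unitary. Then $R$ and $U$ are representations of $S_\nu$.

For $n\in N(\nu)\subseteq P$ we have $R_n=\chi_\nu(n)^{-1}\pi_\nu(n)$, hence $U_n=\chi_\nu(n)^{-1}$. Since commutators in $S_\nu$ belong to $N(\nu)$, it follows that
\[
c_\nu(gN,g'N)=\chi_\nu(gg'g^{-1}g'^{-1})^{-1}\qquad(g,g'\in S_\nu).
\]
Differentiating this bicharacter gives $c_\nu(x,x')=\ee^{-\ie\nu([\tilde x,\tilde x'])}$ for $x,x'\in\bg_\nu$.
\end{proof}

\subsection{Generic continuous trace}
We use the following facts from semialgebraic geometry \cite{vdD98}. Semialgebraic equivalence relations have semialgebraic choices of representatives. Semialgebraic sets are $\Cc^1$-manifolds, and semialgebraic maps are of class $\Cc^1$, outside subsets of smaller dimension. Semialgebraic sets are locally connected and have finitely many components. The frontier $\overline Y\setminus Y$ of a nonempty semialgebraic set $Y$ has smaller dimension than $Y$.

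We also use the nilpotent case of the main theorem of \cite{BB25a} (see also \cite[Th.~4.11]{BBL17}). Fix a Jordan--H\"older sequence $(\nn_j)$ of $\nn$. The \emph{fine layers} are the finitely many semialgebraic sets obtained by fixing all the numbers $\dim\nn_j(\nu|_{\nn_j})$. Every subquotient of $C^*(N)$ whose spectrum lies in one fine layer has continuous trace.

\begin{proposition}\label{gen}
Let $F\subseteq\nn^*$ be nonempty, closed, $H$-invariant and semialgebraic. Then there is a closed $H$-invariant semialgebraic set $F'\subseteq F$, with $\dim F'<\dim F$, such that $C^*(G)_{F\setminus F'}$ has continuous trace and finite-dimensional spectrum.
\end{proposition}

\begin{proof}
\emph{Step 1: a cross-section.} The $H$-orbits are the orbits of the semialgebraic group $\overline G$. So there is a semialgebraic $H$-invariant map $r\colon F\to F$ with $r(\nu)\in H\nu$. Let $X$ be the set of points near which $F$ is a $\Cc^1$-manifold of dimension $\dim F$ and $r$ is of class $\Cc^1$. This set is semialgebraic, invariant and open in $F$, and $\dim(F\setminus X)<\dim F$.

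The map $r$ is a $\Cc^1$-retraction of $X$. Hence $\Sigma:=r(X)$ is a submanifold, and $r\colon X\to\Sigma$ is a submersion along $\Sigma$, and then everywhere by invariance. Its fibres are the orbits. So $H\times\Sigma\to X$ is a submersion, and in particular it is open.

\emph{Step 2: shrinking the cross-section.} We may replace $\Sigma$ by a dense open semialgebraic subset, and $X$ by its preimage under the open map $r$. This preserves the inequality $\dim(F\setminus X)<\dim F$.

The groups $T_\sigma$ form a semialgebraic family, and a torus has only countably many closed subgroups. Since countable semialgebraic sets are finite, only finitely many groups $T_\sigma$ occur. We can therefore arrange the following on each connected component of $\Sigma$:
\begin{itemize}
\item the component lies in one fine layer, and $T_\sigma$ is constant on it;
\item $\bg_\sigma$ has a basis that is continuous and semialgebraic in $\sigma$, so that the pairs $(\Pc_\sigma,E_\sigma)$ are identified with a fixed pair $(\Pc,E)$;
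\item under this identification, $\beta_\sigma$ and $\inv\beta_\sigma$ are continuous in $\sigma$.
\end{itemize}
Put $F':=F\setminus X$. By Lemma~\ref{morita}, it suffices to show that $\Ac[X]\rtimes\EE$ has continuous trace and finite-dimensional spectrum. We may treat the components of $\Sigma$ separately.

Let $\Sigma'$ be the closed set of integral points of $\Sigma$. It is defined by requiring finitely many linear forms to take values in $2\pi\ZZ$. So it is locally semialgebraic, and hence locally connected. Through $r$, the algebra $\Ac[X]$ is a $\Cc_0(\Sigma')$-algebra, and $\alpha$ is $\Cc_0(\Sigma')$-linear. It is thus enough to work over a small compact neighbourhood $\Sigma_0$ of an arbitrary point $\sigma_0\in\Sigma'$. Put $\Bc:=\Ac[H\Sigma_0]$, and identify $E$ with $E_{\sigma_0}$.

\emph{Step 3: making the stabilizer and the obstruction constant.} By Step~2, if $\Sigma_0$ is small there is a continuous map $\sigma\mapsto L_\sigma\in\GL(\EE)$ on $\Sigma_0$ with $L_\sigma E=E_\sigma$ and $L_\sigma|_\tg={\rm id}$. For any continuous family with $L_\sigma E=E_\sigma$, the continuous bijection
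\begin{equation}\label{product}
\Sigma_0\times\EE/E\to\widehat\Bc,\qquad(\sigma,x+E)\mapsto(L_\sigma x)\cdot N\sigma,
\end{equation}
is open by Step~1, so it is a homeomorphism. Let $\Bc_0$ be the quotient of $\Bc$ with spectrum $\Sigma_0\times\{0\}$. It has continuous trace, because $\Sigma_0$ lies in one fine layer.

For $t\in\widetilde T_{\sigma_0}$, the automorphism $\alpha_t$ of $\Bc_0$ fixes the spectrum, so it is locally inner. Hence $\varepsilon_\sigma(t,t')$ is continuous in $\sigma$. There are only finitely many possible bicharacters $\varepsilon_\sigma$, so we may assume that $\varepsilon_\sigma$ is constant on $\Sigma_0$.

For $\sigma\in\Sigma'$, the fibre of $\Ac[X]\rtimes\EE$ over $\sigma$ is of type~I. By (I), it is Morita equivalent to $\Ac(N\sigma)\rtimes E_\sigma$. Thus $c_\sigma$ is of type~I. By Lemmas~\ref{mackey} and~\ref{normal}(ii), the continuous function $\inv\beta_\sigma$ takes only countably many values on $\Sigma'$. Since $\Sigma'$ is locally connected, this function is locally constant.

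By Lemma~\ref{normal}(i), the forms $\beta_\sigma$ with $\sigma\in\Sigma'$ near $\sigma_0$ lie in a single $\GL(\Pc,\Wc)$-orbit. This orbit is semialgebraic, hence locally closed, so its orbit map has continuous local sections. The group $\GL(\Pc,\Wc)$ preserves $E$ and $\varepsilon_\sigma$. After shrinking $\Sigma_0$ and composing $L_\sigma$ with such a section, extended by the identity on a complement of $\Pc$ in $\EE$, we obtain a continuous family with
\[
L_\sigma E=E_\sigma,\qquad c_\sigma(L_\sigma x,L_\sigma y)=c_{\sigma_0}(x,y)\quad(x,y\in E,\ \sigma\in\Sigma_0).
\]

\emph{Step 4: conclusion.} Define an action $\alpha'$ of $\EE$ on $\Bc$ by letting $\alpha'_x$ act as $\alpha_{L_\sigma x}$ on the fibre over $\sigma$. The fibrewise change of variables $x\mapsto L_\sigma x$ gives $\Bc\rtimes_\alpha\EE\simeq\Bc\rtimes_{\alpha'}\EE$. In the coordinates \eqref{product}, $\alpha'$ acts by translation on $\EE/E$. By (I), $\Bc\rtimes_{\alpha'}\EE$ is Morita equivalent to $\Bc_0\rtimes_{\alpha'}E$. The group $E$ acts trivially on $\widehat{\Bc_0}$, with constant type~I bicharacter $c_{\sigma_0}$. By Lemma~\ref{constant}, this crossed product has continuous trace, and its spectrum has dimension at most $d+\dim\EE$.
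\end{proof}

\section{Main results}\label{main}

\begin{theorem}\label{mainA}
Let $G$ be an exponential Lie group and let $\Sc$ be a subquotient of $C^*(G)$. Let $\Gamma=\widehat\Sc$, and let $X\subseteq\gg^*$ be the union of the corresponding coadjoint orbits. The following assertions are equivalent:
\begin{enumerate}[{\rm(i)}]
\item $\Sc$ has continuous trace.
\item $\Gamma$ is Hausdorff and, for every $\xi\in X$ and every complement $\mg$ of $\gg(\xi)$ in $\gg$, some neighbourhood of $\xi$ in $X\cap(\xi+\mg^\perp)$ meets each orbit at most once.
\item The set $\Gamma_0$ of characters in $\Gamma$ is open and closed, $\Gamma$ is Hausdorff, and
\[
\Sc\simeq\Cc_0(\Gamma_0)\oplus\Cc_0(\Gamma\setminus\Gamma_0,\Kc).
\]
\end{enumerate}
In particular, every continuous-trace subquotient of $C^*(G)$ is Morita equivalent to a commutative $C^*$-algebra.
\end{theorem}

\begin{theorem}\label{mainB}
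Let $G$ be a connected solvable Lie group, not necessarily simply connected, and let $d=\dim\overline{[G,G]}$. The following assertions are equivalent:
\begin{enumerate}[{\rm(i)}]
\item $G$ is of type~I.
\item $C^*(G)$ has a composition series with at most $d+1$ subquotients, each having continuous trace and finite-dimensional spectrum.
\item $C^*(G)$ is solvable.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{length}
If $G$ is exponential, then $C^*(G)$ is solvable of length at most $\dim[\gg,\gg]+1$. The bound is attained for every value of $\dim[\gg,\gg]$.
\end{corollary}

\begin{remark}
Theorem~\ref{mainA} does not extend to all solvable groups of type~I. If $\RR$ acts on $\CC^2$ by scalar rotations, then the ideal $\Cc_0(\CC^2\setminus\{0\})\rtimes\RR$ of $C^*(\CC^2\rtimes\RR)$ has continuous trace and nonzero Dixmier--Douady class, by \cite[\S4]{RaRo88}.

Theorem~\ref{mainB} also settles the question of solvability for all connected amenable Lie groups. If such a group is not solvable, it has a nontrivial compact semisimple quotient. Its irreducible representations then have infinitely many different dimensions, which is impossible for a solvable $C^*$-algebra. We make no claim about nonamenable groups.
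\end{remark}

\begin{proof}[Proof of Theorem~\ref{mainA}]
Each of the three assertions implies Hypothesis~\ref{hyp}. Since the ball $\Omega$ may be taken arbitrarily small, Proposition~\ref{fell} shows that (i) and (ii) are equivalent. Clearly (iii) implies (i).

Assume (i). By Lemma~\ref{slice}, $\Gamma$ is finite-dimensional and the orbit dimension is locally constant on it. So $\Gamma_0$ is open and closed, and $\Sc=\Sc[\Gamma_0]\oplus\Sc[\Gamma\setminus\Gamma_0]$. The first summand is commutative. The second is isomorphic to $\Cc_0(\Gamma\setminus\Gamma_0,\Kc)$ by Theorem~\ref{DD} and Lemma~\ref{triv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainB}]
Assume (i). Repeated use of Proposition~\ref{gen} gives closed sets $\nn^*=F_0\supseteq F_1\supseteq\cdots\supseteq F_{d+1}=\emptyset$ with $\dim F_j\le d-j$. The ideals $C^*(G)_{\nn^*\setminus F_j}$ form the series required in (ii).

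Assume (ii), and let $\Jc$ be the intersection of the kernels of all characters of $C^*(G)$. Then $C^*(G)/\Jc$ is commutative. By Lie's theorem, all irreducible representations of $\Jc$ are infinite-dimensional. Intersecting the given series with $\Jc$, we obtain subquotients to which Lemma~\ref{triv} applies. So $\Jc$ is solvable, and (iii) follows.

Finally, solvable $C^*$-algebras are of type~I, so (iii) implies (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{length}]
In the notation of Section~\ref{generic} we have $Z=\{1\}$ and $\nn=[\gg,\gg]$. Apply \eqref{restr} at $t=1$ along a chain of ideals from $\nn$ to $\gg$. This shows that $C^*(G)_X$ is the subquotient defined by $\{\xi\in\gg^*:\xi|_\nn\in X\}$. Condition (ii) of Theorem~\ref{mainA} is invariant under dilations. Hence, if $C^*(G)_X$ has continuous trace, so does $C^*(G)_{tX}$ for every $t>0$.

Suppose that the set $F$ in Proposition~\ref{gen} is a cone of positive dimension, and let $F'$ be as in that proposition. Put
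\[
Y:=\{(t\eta,t):\eta\in F',\ t>0\},\qquad F'':=\{0\}\cup\{\nu:(\nu,0)\in\overline Y\}.
\]
Then $F''\subseteq F$ is a closed $H$-invariant semialgebraic cone. The frontier of $Y$ has dimension at most $\dim F'$, so $\dim F''<\dim F$.

Any two points of $F\setminus F''$ belong to $F\setminus tF'=t(F\setminus F')$ for all small $t>0$. So any two points in the spectrum of $C^*(G)_{F\setminus F''}$ lie in the spectrum of a common continuous-trace ideal. This algebra therefore has Hausdorff spectrum and satisfies Fell's condition, that is, it has continuous trace.

Iterating, we obtain cones $\nn^*=F_0\supseteq\cdots\supseteq F_n=\{0\}$, with $n\le\dim\nn$, such that each $C^*(G)_{F_j\setminus F_{j+1}}$ has continuous trace. These subquotients have no characters, so they have the form $\Cc_0(\Gamma_j,\Kc)$ by Theorem~\ref{mainA}. The remaining quotient $C^*(G/N)$ is commutative. This proves the bound.

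For sharpness, let $G$ be the product of $d\ge1$ copies of the connected $ax+b$ group, so that $\dim[\gg,\gg]=d$. Let $\pi$ be an infinite-dimensional irreducible representation of one factor. It weakly contains the trivial representation. The points $\gamma_j=[1^{\otimes j}\otimes\pi^{\otimes(d-j)}]$, $0\le j\le d$, are distinct, and $\gamma_k$ lies in the closure of $\gamma_j$ for $k>j$. No two of them belong to the same Hausdorff subset of $\widehat G$, so the length is at least $d+1$. For $d=0$, take $G=\RR$.
\end{proof}

\begin{remark}
Let $G$ be exponential and let $X\subseteq\gg^*$ be any locally closed invariant set. By Theorem~\ref{mainB}, $X/G$ has a finite filtration by open sets with Hausdorff layers. Proposition~\ref{KK} and the five lemma then give $K_*(C^*(G)[X])\simeq K^*(X)$. Thus the coadjoint orbits determine the $K$-theory of every subquotient of $C^*(G)$.
\end{remark}

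\end{document}
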